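# Splash, cusp or thinning: the singularities of the two-dimensional Navier–Stokes equations with free boundary conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a bounded, simply connected mass of viscous incompressible fluid in the plane, without surface tension, for smooth data of any size. We prove that a solution can break down in finite time in only three ways: the fluid becomes infinitely thin somewhere, its surface touches itself from the outside, or its surface forms an inward cusp. More precisely, as long as the John constant of the fluid domain is bounded, the velocity is bounded in $H^1$ and the Riemann map is bounded in $C^{1,\sigma}$ for every $\sigma<1$. Nothing is assumed about the velocity, the slope or the curvature. In particular, a solution stays smooth while the chord-arc constant of its boundary stays bounded. The proof rests on an $L_3$-estimate for the Stokes system in John domains, and on the fact that the conformal moments of the domain are driven by the acceleration of the fluid rather than by its strain.

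## 1. Introduction

### 1.1. Formulation of the problem

Let $\Omega_0\subset\mathbb R^2$ be a bounded, simply connected domain with smooth boundary. A viscous fluid of unit density that initially fills $\Omega_0$ and is surrounded by vacuum obeys

$$
\left\{\begin{aligned}
D_tv&=\operatorname{Div}\mathbb T, & \operatorname{div}v&=0 &&\text{in }\Omega(t),\\
\mathbb T\boldsymbol n&=0, & V_{\partial\Omega(t)}&=v\cdot\boldsymbol n &&\text{on }\partial\Omega(t),\\
v|_{t=0}&=v_0, & \Omega(0)&=\Omega_0 .
\end{aligned}\right.\tag{1.1}
$$

Here $D_t=\partial_t+v\cdot\nabla$, and $\mathbb T=\mathbb T(v,P)=\mu\mathbb D(v)-P\mathbb I$ with $\mathbb D(v)=\nabla v+(\nabla v)^\top$ and a constant $\mu>0$. We write $\boldsymbol n$ for the outer normal and $V_{\partial\Omega(t)}$ for the normal speed of the boundary.

Let $X$ be the flow of $v$. We call a solution *smooth* on a time interval $J$ if $X$, $v\circ X$ and $P\circ X$ belong to $C^\infty(\overline{\Omega_0}\times J)$ and $X(\cdot,t)$ embeds $\overline{\Omega_0}$ for each $t\in J$.

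In a fixed plane domain, smooth Navier–Stokes flows never break down. For (1.1) this is false, because the surface can collide with itself. The natural substitute for the global regularity theorem is a list of everything that can go wrong, and we provide one.

### 1.2. Problem reformulation

Lagrangian coordinates require a bound for $\int\|\nabla v\|_{L_\infty}dt$, which the energy does not give. We therefore identify $\mathbb R^2$ with $\mathbb C$ and describe $\Omega(t)$ by a conformal map $w(\cdot,t)$ of the unit disc $\mathbb U$. Set

$$
f=\partial_\zeta w,\qquad a=D_tv,\qquad M_g=\int_{\mathbb U}g\,|f|^2\quad(g\text{ holomorphic}).\tag{1.2}
$$

The moments $M_g$ will be our unknowns. Their time derivatives can be expressed through $a$, with no derivative of $v$ appearing (Lemma 4.2). In turn, they control $f$ even where $f$ nearly vanishes (Lemma 5.1).

### 1.3. References overview

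Local solvability of (1.1) goes back to Solonnikov [So] and, for a layer, to Beale [Be]. Global results require small data. In the half-space they have been brought down to critical Besov spaces by Danchin, Hieber, Mucha and Tolksdorf [DHMT], by Ogawa and Shimizu [OS], and by Shibata and Watanabe [SW]. The last paper also constructs local solutions for large data. Our starting point is the question of how large solutions can end.

Splash singularities were constructed by Castro, Córdoba, Fefferman, Gancedo and Gómez-Serrano [CCFGG] and by Coutand and Shkoller [CS]; see Giga and Gu [GG] for the capillary case. Breakdown criteria are known for ideal fluids, for instance that of Hao, Luo and Yang [HLY], but they involve norms of the curvature and of the velocity gradient or vorticity. Large density patches in the plane remain regular [DM], but in that model viscosity acts in the vacuum too, so the Stokes operator does not see the interface. We know of no earlier criterion for (1.1) that involves only the shape of the domain.

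Several of our tools have clear ancestors.

- For Stokes flow without inertia, the conformal approach is due to Hopper [Hop]. Cummings, Howison and King [CHK] showed that $M_{\zeta^j}$ is then conserved at zero surface tension, and Howison and Richardson [HR] found cusps in such flows under suction.
- Testing with $D_tv$ and exploiting a Jacobian in the pressure term follow Hoff [Hof] and Desjardins [De].
- Section 3 uses Maz'ya's method of weighted positivity [Maz], an identity of Miranda [Mi], and the decay exponent of Kondrat'ev and Oleinik [KO]. Its outcome is a biharmonic counterpart of a theorem of Brennan [Br].
- Lemma A.1 is a boundary version of the pressure-free Caccioppoli inequality [Ji].
- The decreasing exponent in Section 7 is the device of Bahouri and Chemin [BC].

### 1.4. Main results for the free boundary problem

Write $d(z)=\operatorname{dist}(z,\partial\Omega)$.

**Definition 1.1.** The *John constant* $K(\Omega)$ is the infimum of the numbers $K$ with the following property. There is $z_*\in\Omega$ such that each $z\in\Omega$ is joined to $z_*$ by a curve $\gamma$ in $\Omega$, parametrized by arc length from $z$, with $d(\gamma(s))\ge s/K$.

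For simply connected plane domains, a bound on $K(\Omega)$ is quantitatively equivalent to the following condition [NV]: every straight crosscut of $\Omega$ of length $l$ cuts off a piece of diameter at most $Cl$. Thus $K(\Omega)$ is large exactly when the fluid has a thin neck or a thin finger. Narrow gaps of vacuum do not affect it.

**Theorem 1.2.** *Let $T<\infty$, and let $(\Omega,v,P)$ be a smooth solution of (1.1) on $[0,T)$ with $\sup_{t<T}K(\Omega(t))<\infty$. Then the following assertions hold.*

1. *$\displaystyle\sup_{t<T}\|v\|_{H^1(\Omega(t))}^2+\int_0^T\|D_tv\|_{L_2(\Omega(t))}^2\,dt<\infty$.*
2. *Suitably normalized conformal maps $w(\cdot,t):\mathbb U\to\Omega(t)$ converge as $t\to T$ in $C^{1,\sigma}(\overline{\mathbb U})$ for every $\sigma<1$. The limit $w_T$ is univalent in $\mathbb U$.*
3. *If $w_T$ is injective on $\partial\mathbb U$ and $w_T'$ has no zero there, then the solution is smooth on $[0,T]$.*
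4. *If $w_T'(\zeta_0)=0$, then $z_0=w_T(\zeta_0)$ is an inward cusp of $w_T(\mathbb U)$ in the following sense. The angular measure $\vartheta(\rho)$ of $\{|z-z_0|=\rho\}\setminus w_T(\mathbb U)$ satisfies*

$$
\lim_{R\to0}\frac1{\log(1/R)}\int_R^1\vartheta(\rho)\,\frac{d\rho}\rho=0.\tag{1.3}
$$

**Corollary 1.3.** *If a smooth solution on $[0,T)$, $T<\infty$, does not extend smoothly to $[0,T]$, then one of the following occurs.*

- *Thinning: $\limsup_{t\to T}K(\Omega(t))=\infty$.*
- *Splash: assertions 1 and 2 hold, and $w_T$ has a double point on $\partial\mathbb U$.*
- *Cusp: assertions 1 and 2 hold, and (1.3) holds at some boundary point.*

**Corollary 1.4.** *Let a solution be smooth on $[0,T)$, $T<\infty$. Suppose that, for some $C$ and all $t<T$, any two points $z,z'\in\partial\Omega(t)$ are joined by a boundary arc of length at most $C|z-z'|$. Then the solution is smooth on $[0,T]$.*

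**Remark 1.5.** Unless the fluid thins, no corner of angle different from $2\pi$ can form, and the curvature cannot blow up without a splash or a cusp. This holds although (1.1) has no smoothing effect on the boundary. We make no claim about whether thinning or cusps actually occur, and we do not determine the order of a cusp. The method is two-dimensional.

### 1.5. Results for the Stokes system with free boundary conditions

The first assertion of Theorem 1.2 comes from a stationary estimate whose constant does not depend on the smoothness of the boundary.

**Theorem 1.6.** *Let $\Omega$ be a smooth, bounded, simply connected domain of area $1$ with $K(\Omega)\le K$. Let $v,P\in C^\infty(\overline\Omega)$ satisfy $\operatorname{Div}\mathbb T=a$ and $\operatorname{div}v=0$ in $\Omega$, and $\mathbb T\boldsymbol n=0$ on $\partial\Omega$. Then, with $C=C(K,\mu)$,*

$$
\|\mathbb D(v)\|_{L_3}^3\le C\|\mathbb D(v)\|_{L_2}^2\|a\|_{L_2},\qquad
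\Big|\int_\Omega P\det\nabla v\Big|\le C\big(\|\mathbb D(v)\|_{L_2}^2+\|v\|_{L_2}^2\big)\|a\|_{L_2}.
$$

### 1.6. Structure of the paper

Section 2 lists known facts, and Section 3 proves Theorem 1.6. Section 4 bounds the velocity and derives the equation for the moments. Section 5 shows that the moments control the conformal map. Section 6 improves the regularity of the acceleration on scales where the boundary is flat. Section 7 closes the estimates and proves the main results. Two technical tools are proved in the appendices.

## 2. Preliminaries

### 2.1. Notation

By scaling, we assume that the fluid has area $1$ and that $\mu=1/4$. We write $\|\cdot\|_p$ for the norm of $L_p$, and $H^m=W^m_2$. Let $S_R=\{z\in\Omega:d(z)<R\}$, and let $\mathsf F^\circ$ be the trace-free part of a matrix $\mathsf F$. Vectors are complex numbers, $\partial$ and $\bar\partial$ are the Wirtinger derivatives, $\nabla^\perp=i\nabla$, and $(\nabla v)_{jk}=\partial_kv_j$. For $\zeta,\zeta_0\in\overline{\mathbb U}$ we set

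$$
\delta=1-|\zeta|^2,\qquad y=1-|\zeta_0|^2,\qquad \varrho=|1-\bar\zeta_0\zeta|.
$$

Constants in $\lesssim$ and $\approx$ may depend on the bound $K$ for the John constant. From Section 4 on, they may also depend on $T$, on $\|v_0\|_{H^1}$, and on the exponent $\sigma_1$ fixed in Section 5.

### 2.2. Conformal maps and John domains

For a conformal map $w:\mathbb U\to\Omega$ with $f=w'$, Koebe's theorems [Po, Ch. 1] give

$$
d(w(\zeta))\approx\delta|f(\zeta)|,\qquad \delta^j|f^{(j)}|\lesssim|f|,\qquad \frac{|f(\zeta_0)|}{|f(\zeta)|}\lesssim\frac{\varrho^4}{\delta y^3}.\tag{2.1}
$$

**Proposition 2.1.** *Let $\Omega$ be as in Theorem 1.6. Then $\operatorname{diam}\Omega\approx\max d\approx1$, and the following hold.*

1. *[Po, §5.2] If $d(w(0))\gtrsim1$, then $\delta|f|\lesssim\delta^\kappa$ for some $\kappa=\kappa(K)>0$, and $|w(\zeta)-w(\zeta_0)|\lesssim y|f(\zeta_0)|$ for $|\zeta-\zeta_0|\le100y$.*
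2. *[Bo, Hu] For $h$ of mean zero, $\|h\|_2\lesssim\|\nabla h\|_1$, $\ \|h\|_\infty\lesssim\|\nabla h\|_3$, and $\|h\|_2\lesssim\|d\,\nabla h\|_2$.*
3. *[ADM, Lo] For $j=0,1$ and $p=2,3$, $\ \inf_{\mathsf r}\|d^j\nabla(u-\mathsf r)\|_p\lesssim\|d^j\mathbb D(u)\|_p$, where $\mathsf r$ runs over the infinitesimal rigid motions.*

### 2.3. Two inequalities

Wente's inequality [We] holds with an absolute constant in simply connected domains, by conformal invariance:

$$
\Big|\int h\,\nabla u_1\cdot\nabla^\perp u_2\Big|\lesssim\|\nabla h\|_2\|\nabla u_1\|_2\|\nabla u_2\|_2,\qquad h\in H^1_0.\tag{2.2}
$$

Next, for smooth $k>0$ and $u\in C_0^\infty(\Omega)$, an integration by parts gives

$$
\int\big(2k|\nabla u|^2+u\nabla k\cdot\nabla u\big)=\int k\Big(2\big|\nabla u+\tfrac12u\nabla\log k\big|^2+\tfrac12u^2\Delta\log k\Big).\tag{2.3}
$$

We deduce that

$$
\|\nabla u/d\|_2+\|u/d^2\|_2\lesssim\|\nabla^2u\|_2,\qquad u\in H^2_0(\Omega).\tag{2.4}
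$$

Indeed, the first term is bounded by Hardy's inequality in $\mathbb U$ and (2.1). For the second, use (2.3) with $k=(\delta|f|)^{-2}\circ w^{-1}\approx d^{-2}$, for which $\Delta\log k=8k$ and $|\nabla k|\lesssim k^{3/2}$.

## 3. The Stokes system in John domains

In this section $\Omega$ is as in Theorem 1.6, and $d(w(0))\gtrsim1$. Functions in $H_0^2(\Omega)$ are extended by zero. Every circle centred on $\partial\Omega$ meets $\mathbb C\setminus\Omega$, because this set is connected and unbounded.

### 3.1. Estimates for clamped plates

**Lemma 3.1.** *For $A\in H_0^2(\Omega)$ and $B=B(z_0,R)$ with $z_0\in\partial\Omega$,*

$$
\sum_{j=0}^2R^{j-2}\|\nabla^jA\|_{L_2(B)}\lesssim\|(\nabla^2A)^\circ\|_{L_2(B)}.
$$

*Proof.* We may take $A\in C_0^\infty(\Omega)$, $z_0=0$ and $R=1$. By Korn's inequality for $\nabla^\perp A$, there are $c\in\mathbb R$ and $c'\in\mathbb C$ such that the $H^1(B)$-norm of $e=\nabla A-cz-c'$ is bounded by the right-hand side. Since $\nabla A$ vanishes somewhere on $|z|=\rho$, we have $\big||c|\rho-|c'|\big|\le\max_{|z|=\rho}|e|$. Squaring and integrating against $\rho\,d\rho$ gives $|c|+|c'|\lesssim\|e\|_{H^1(B)}$. This bounds $\nabla A$ in $H^1(B)$, and Poincaré's inequality on circles bounds $A$. ∎

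Let $\mathsf g=-\log|w^{-1}|$ be the Green function of $\Omega$.

**Lemma 3.2.** *Let $0<\gamma<1$, and let $u\in C^\infty(\overline\Omega)$ vanish on $\partial\Omega$ together with its gradient. Then*

$$
\int\omega|\nabla^2u|^2\le C_\gamma\int\nabla^2u:\nabla^2(\omega u)\tag{3.1}
$$

*in each of the following cases:*

- *(a) $\omega=|z-z_0|^{-\gamma}$ with $z_0\in\partial\Omega$;*
- *(b) $\omega=\mathsf g^{-\gamma}$ and $\operatorname{supp}u\subset\{\mathsf g<1\}$.*

*Proof.* Since $d^{-\gamma}\in L_1$, a cutoff and dominated convergence reduce the claim to $u\in C_0^\infty(\Omega)$.

(a) Put $\nu=\gamma/2$, $z-z_0=e^{s+i\theta}$ and $u=e^{(1+\nu)s}\phi$. The integral on the right of (3.1) equals

$$
\iint\Big(\phi_{ss}^2+2\phi_{s\theta}^2+(2-6\nu^2)\phi_s^2+\big[\phi_{\theta\theta}^2-2(1+\nu^2)\phi_\theta^2+(1-\nu^2)^2\phi^2\big]\Big)\,d\theta\,ds .
$$

For fixed $s$, the function $\phi(s,\cdot)$ vanishes near some angle. Cutting the circle there, we may expand it in the functions $e^{ij\theta}$, $j\in\frac12+\mathbb Z$. The bracket has symbol $(j^2-(1+\nu)^2)(j^2-(1-\nu)^2)$. For these $j$ it is at least $c_\gamma(1+j^4)$, because $\nu<1/2$. So the integral controls $\|\phi\|_{H^2}^2$, and hence the left side of (3.1).

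(b) Put $h=\mathsf g^\gamma$, $u=h\phi$, and

$$
k=-\Delta h=\gamma(1-\gamma)\mathsf g^{\gamma-2}|\nabla\mathsf g|^2 .
$$

By (2.1), $|\nabla\mathsf g|/\mathsf g\approx1/d$ and $|\nabla^jh|\lesssim h/d^j$ on the support of $u$. Since $\log|\nabla\mathsf g|$ is harmonic there,

$$
\Delta\log k=(2-\gamma)|\nabla\mathsf g|^2/\mathsf g^2\approx d^{-2}.
$$

The integral on the right of (3.1) is $\mathcal I=\int h\phi\Delta^2\phi$. Miranda's identity reads

$$
\Delta(|\nabla\phi|^2-\phi\Delta\phi)=2|(\nabla^2\phi)^\circ|^2-\phi\Delta^2\phi .
$$

Multiply it by $h$ and use (2.3) together with $|\nabla\log k|\lesssim1/d$. This gives

$$
\mathcal I\ge\int k(|\nabla\phi|^2-\phi\Delta\phi)=\int\big(2k|\nabla\phi|^2+\phi\nabla k\cdot\nabla\phi\big)\ge c_\gamma\int h\Big(\frac{|\nabla\phi|^2}{d^2}+\frac{\phi^2}{d^4}\Big).
$$

Expanding $\mathcal I=\int\nabla^2\phi:\nabla^2(h\phi)$ now shows that $\mathcal I$ controls $\int h|\nabla^2\phi|^2$ as well. Therefore it controls $\int h^{-1}|\nabla^2u|^2$. ∎

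For a dyadic arc $I\subset\partial\mathbb U$ of generation $j\ge0$, put $|I|=2^{-j}$, and let $\zeta_I$ be $1-|I|$ times its midpoint. Define

$$
Q_I=w\big(\{\zeta:\ \zeta/|\zeta|\in I,\ |I|/2<1-|\zeta|\le|I|\}\big),\qquad \ell_I=|I|\,|f(\zeta_I)|.
$$

The cells $Q_I$ tile $\Omega$. On $Q_I$ we have $d\approx\operatorname{diam}Q_I\approx|Q_I|^{1/2}\approx\ell_I$. We use the norm

$$
[\mathsf F]=\Big(\sum_I\ell_I^{-1}\|\mathsf F\|_{L_2(Q_I)}^3\Big)^{1/3}.
$$

If $\mathsf F$ is supported where $d\gtrsim R$, then clearly $[\mathsf F]\lesssim R^{-1/3}\|\mathsf F\|_2$.

**Proposition 3.3.** *If $R\le1$ and $A\in H_0^2(\Omega)$ is biharmonic in $S_R$, then*

$$
[1_{S_R}\nabla^2A]\lesssim R^{-1/3}\|\nabla^2A\|_{L_2(S_R)}.
$$

*Proof.* **Step 1: Localization.** Fix a small $c=c(K)$. Cells with $\ell_I>cR$ cause no difficulty. Every other arc lies in a maximal dyadic arc $J$ with $\ell_J\le cR$, and then $\ell_J\approx cR$. Choose $z_J\in w(J)$. If $c$ is small, then $|J|$ is small by (2.1), and Proposition 2.1(1) shows that $w$ maps $\{|\zeta-\zeta_J|\le20|J|\}$ into $B(z_J,R/4)$.

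The discs $B(z_J,R)$ have bounded overlap, since they contain the disjoint cells $Q_J$. Put

$$
E_I=\|\nabla^2A\|^2_{L_2(Q_I)},\qquad E=\|\nabla^2A\|^2_{L_2(B(z_J,R))}.
$$

It suffices to show that $\sum_{I\subset J}\ell_I^{-1}E_I^{3/2}\lesssim R^{-1}E^{3/2}$. By Lemma 3.1, and by (2.4) applied to a cutoff of $A$,

$$
\int_{B(z_J,R/2)}\big(|\nabla^2A|^2+d^{-2}|\nabla A|^2+d^{-4}A^2\big)\lesssim E.\tag{3.2}
$$

**Step 2: Two decay estimates.** For $\gamma,\gamma'\in(0,1)$ we claim that

$$
E_I\lesssim(\ell_I/R)^\gamma E\quad(I\subset J),\qquad\sum_{I\subset J}(|J|/|I|)^{\gamma'}E_I\lesssim E.\tag{3.3}
$$

The function $A$ is smooth in $S_R$ up to $\partial\Omega$. Apply (3.1) to $u=\chi A$, where $\chi$ is a cutoff supported in $B(z_J,R)$, and subtract $\int\nabla^2A:\nabla^2(\omega\chi^2A)=0$ from the right-hand integral. Every remaining term contains a derivative of $\chi$.

For the first estimate, let $\chi$ be a Euclidean cutoff equal to $1$ on $B(z_J,R/2)$, and let $\omega=|z-z_0|^{-\gamma}$ with $z_0\in w(I)$. By Lemma 3.1 the remaining terms are $O(R^{-\gamma}E)$. By Proposition 2.1(1), $\omega\gtrsim\ell_I^{-\gamma}$ on $Q_I$.

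For the second, let $\omega=\mathsf g^{-\gamma'}$. Let $\chi\circ w$ be a cutoff that equals $1$ for $|\zeta-\zeta_J|\le10|J|$ and $0$ for $|\zeta-\zeta_J|\ge20|J|$. Then $|\nabla^j\chi|\lesssim(\mathsf g/|J|)d^{-j}$ for $j=1,2$. By (3.2) the remaining terms are $O(|J|^{-\gamma'}E)$. This proves (3.3).

**Step 3: Summation.** Let $0<\eta<1/2$, $\gamma=1-\eta/2$ and $\gamma'=(2-\eta)(1-\gamma/2)=1-\eta^2/4$. Call an arc $I\subset J$ with $|I|=2^{-j}|J|$ *good* if $\ell_I\ge2^{-(2-\eta)j}\ell_J$, and *bad* otherwise. By (3.3),

$$
\sum_{\rm good}\ell_I^{-1}E_I^{3/2}\lesssim R^{-1}E^{1/2}\sum_{\rm good}(R/\ell_I)^{1-\gamma/2}E_I\lesssim R^{-1}E^{3/2}.
$$

A bad arc satisfies $|f(\zeta_I)|\le2^{-j/2}|f(\zeta_J)|$. Since $\delta|f'/f|\lesssim1$, the means of $\log|f|$ over the dyadic arcs $I$ differ from $\log|f(\zeta_I)|$ by $O(1)$. They therefore form a martingale with universally bounded increments [Mak]. By Azuma's inequality there are at most $C2^{(1-c_1)j}$ bad arcs at level $j$, with an absolute $c_1>0$.

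By the first estimate in (3.3), each bad arc contributes at most

$$
CR^{-1}E^{3/2}\,2^{-(2-\eta)(3\gamma/2-1)j}\le CR^{-1}E^{3/2}\,2^{-(1-2\eta)j}.
$$

The sum converges once $2\eta<c_1$. ∎

### 3.2. Proof of Theorem 1.6

**Step 1: The Airy function.** For every $\Xi\in H^1(\Omega)^2$,

$$
\int a\cdot\Xi=-\int\mathbb T:\nabla\Xi .\tag{3.4}
$$

So $a$ is orthogonal to rigid motions, and Proposition 2.1 gives $|\int a\cdot\Xi|\lesssim\|a\|_2\|d\,\mathbb D(\Xi)\|_2$. Taking $\Xi=v$ yields $\|\mathbb D(v)\|_2\lesssim\|a\|_2$. By duality there is a symmetric field $\tau$ with

$$
\|\tau/d\|_2\lesssim\|a\|_2,\qquad \int(\mathbb T-\tau):\nabla\Xi=0\quad\text{for all }\Xi .
$$

Extended by zero, $\mathbb T-\tau$ is divergence free in the plane, so it equals $\operatorname{cof}\nabla^2A$ for some $A$. The exterior is connected, so after subtracting an affine function we have $A\in H_0^2(\Omega)$.

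Cover $S_R$ by discs $B(z_i,2R)$, $z_i\in\partial\Omega$, of bounded overlap. Since $\mathbb T^\circ=\mu\mathbb D(v)$, Lemma 3.1 gives

$$
\|\mathbb T\|_{L_2(S_R)}+\|\nabla^2A\|_{L_2(S_R)}\lesssim\mathcal E:=\|\mathbb D(v)\|_2+R\|a\|_2\qquad(R>0).\tag{3.5}
$$

For $\phi\in H_0^2$ we have $\int\mathbb D(v):\operatorname{cof}\nabla^2\phi=0$. This is the plate equation

$$
\tfrac12\int\nabla^2A:\nabla^2\phi=-\int\tau^\circ:\operatorname{cof}\nabla^2\phi .\tag{3.6}
$$

**Step 2: The boundary layer.** Let $R\le1$ and $R_j=2^{-j}R$, $j\ge0$. Let $A_j\in H_0^2$ solve (3.6) with $\tau$ replaced by $\tau_j=\tau1_{\{R_{j+1}\le d<R_j\}}$. Then $\|\nabla^2A_j\|_2\lesssim\|\tau_j\|_2\lesssim R_j\|a\|_2$, and $A_j$ is biharmonic in $S_{R_{j+1}}$. Proposition 3.3 gives

$$
[\nabla^2A_j]+[\tau_j]\lesssim R_j^{2/3}\|a\|_2 .
$$

The function $A-\sum_jA_j$ is biharmonic in $S_R$. Applying Proposition 3.3 to it and using (3.5), we obtain

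$$
[1_{S_R}\mathbb T]\lesssim R^{-1/3}\mathcal E.\tag{3.7}
$$

**Step 3: Conclusion.** Cover $\Omega$ by discs $B$ of radius $\rho=\min(d,R)/100$, with $d$ evaluated at the centre, whose doubles have bounded overlap. Interior regularity for the Stokes system and Sobolev's inequality give

$$
\|\nabla\mathbb T\|_{L_2(B)}\lesssim\rho^{-1}\|\mathbb D(v)\|_{L_2(2B)}+\|a\|_{L_2(2B)},\qquad
\|\mathsf F\|_{L_3(B)}^3\lesssim\rho^{-1}\|(\mathsf F,\rho\nabla\mathsf F)\|_{L_2(B)}^3 .
$$

Take $\mathsf F=\mathbb T$ if $B$ meets $S_{R/2}$, and $\mathsf F=\mathbb D(v)$ otherwise. Summing and using (3.7), we find

$$
\|\mathbb D(v)\|_3+\|P\|_{L_3(S_{R/2})}\lesssim R^{-1/3}\mathcal E,\qquad\|\nabla P\|_{L_2(\Omega\setminus S_{R/4})}\lesssim\mathcal E/R .
$$

Let $\chi$ be a Lipschitz function of $d/R$ that vanishes on $S_{R/4}$ and equals $1$ outside $S_{R/2}$. By (3.5), $\|\nabla(\chi P)\|_2\lesssim\mathcal E/R$. Using (2.2) for $\chi P$ and Hölder's inequality for $(1-\chi)P$, we get

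$$
\Big|\int P\det\nabla v\Big|\lesssim R^{-1}\mathcal E\|\nabla v\|_2^2+R^{-1/3}\mathcal E\|\nabla v\|_3^2 .
$$

Choose $R=c\|\mathbb D(v)\|_2/\|a\|_2\le1$, or let $R\to0$ if $\mathbb D(v)=0$. Korn's inequality $\|\nabla v\|_p\lesssim\|\mathbb D(v)\|_p+\|v\|_2$ completes the proof. ∎

## 4. The velocity and the evolution of the moments

From now on the hypotheses of Theorem 1.2 are in force. Set $N(t)=1+\|a(t)\|_2$.

### 4.1. Estimates of the velocity

**Proposition 4.1.** *We have $\|v\|_{H^1}\lesssim1$, $\ \int_0^TN^2dt\lesssim1$, and $\|v\|_\infty\lesssim N$.*

*Proof.* The energy identity bounds $\|v\|_2$ and $\int_0^T\|\mathbb D(v)\|_2^2dt$. Since $\nabla v$ is a trace-free $2\times2$ matrix,

$$
\nabla a=D_t\nabla v+(\nabla v)^2=D_t\nabla v-(\det\nabla v)\mathbb I.\tag{4.1}
$$

So (3.4) with $\Xi=a$, followed by Theorem 1.6, gives

$$
\frac\mu4\frac d{dt}\|\mathbb D(v)\|_2^2+\|a\|_2^2=-2\int P\det\nabla v\le\frac12\|a\|_2^2+C(1+\|\mathbb D(v)\|_2^2)^2 .
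$$

Gronwall's and Korn's inequalities give the first two bounds. The third follows from $\|v\|_\infty\lesssim\|v\|_2+\|\nabla v\|_3$ and Theorem 1.6. ∎

For $t_0\in(T-1,T)$, $t_0\ge 0$, put $\varepsilon=\|N\|_{L_2(t_0,T)}$. This tends to $0$ as $t_0\to T$. After time $t_0$, particles move by at most $C\varepsilon$. We can therefore fix a point $z_*$ that stays in the fluid, at distance $\gtrsim1$ from the boundary, for all $t$ near $T$.

Given a boundary particle $Z(t)$, we normalize $w$ by

$$
w(0,t)=z_*,\qquad w(1,t)=Z(t).
$$

Then $w$ is smooth on $\overline{\mathbb U}\times[t_0,T)$. Changing the particle composes $w$ with a rotation, and no constant below depends on the particle. The angular velocity $b$ of boundary particles in the variable $\zeta=e^{i\theta}$ is the real function defined by

$$
w_t+b\,w_\theta=v\circ w\quad\text{on }\partial\mathbb U .\tag{4.2}
$$

It vanishes at $\theta=0$.

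### 4.2. The moment identities

Set $q=(a\circ w)|f|^2$ and $\tilde w=w-w(1)$.

**Lemma 4.2.** *Let $g$ and $h$ be holomorphic near $\overline{\mathbb U}$, with $h(0)=h'(0)=0$. Put $G=\int_0^\zeta gf$ and $H=\int_0^\zeta h/(\zeta^2f)$. Then*

$$
\frac d{dt}M_g=\frac1{2i}\int_{-\pi}^\pi g_\theta\,b\,\overline{\tilde w}\,w_\theta\,d\theta+\int_{\mathbb U}\big(g\,\overline{\tilde w}\,q-G\,\bar q\big),\tag{4.3}
$$

$$
\int_{-\pi}^\pi bh\,d\theta=2i\int_{\mathbb U}Hq .\tag{4.4}
$$

*Proof.* Let $F=\partial v-2P$. As $4\mu=1$, the equations and the stress condition in (1.1) become

$$
\bar\partial F=a,\quad 2\bar\partial\bar v=\bar F-F\quad\text{in }\Omega,\qquad dv=F\,dz\quad\text{along }\partial\Omega .
$$

For the last relation, note that $\mathbb T\boldsymbol n=\frac12\bar\partial v\,\bar{\boldsymbol n}-P\boldsymbol n$ and $dz=i\boldsymbol n\,|dz|$. We regard $g$, $G$ and $H$ as functions of $z$, so that $dG=g\,dz$.

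Green's formula gives $\oint H\,dv=2i\int_\Omega Ha$. Multiplying (4.2) by $dH$ and integrating proves (4.4).

For (4.3), compute $\mathcal J=\oint g\bar v\,dz$ in two ways:

$$
\mathcal J=i\int_\Omega g(\bar F-F),\qquad \mathcal J=-\oint G\bar F\,d\bar z=2i\int_\Omega(g\bar F+G\bar a).
$$

Eliminating $\int g\bar F$ gives $\mathcal J=-2i\int(gF+G\bar a)$. For any constant $c$ we also have

$$
\oint g(\bar z-\bar c)\,dv=2i\int_\Omega\big(gF+g(\bar z-\bar c)a\big).
$$

In the sum, $F$ cancels:

$$
\oint g\big(\bar v\,dz+(\bar z-\bar c)\,dv\big)=2i\int_\Omega\big(g(\bar z-\bar c)a-G\bar a\big).
$$

Now differentiate $M_g=\frac1{2i}\oint g(\bar z-\bar c)\,dz$ along particles, using $D_tg=bg_\theta$. Then take $c=w(1)$. ∎

Let $b_+(\zeta)=\sum_{j\ge1}\hat b(j)\zeta^j$.

**Lemma 4.3.** *We have $|b_+'(0)|+\delta|b_+''|\lesssim N$. Consequently $|b_+'|\lesssim N\log(e/\delta)$, and*

$$
|b(\theta)|\lesssim N|\theta|\log(10/|\theta|),\qquad|\theta|\le\pi.\tag{4.5}
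$$

*Proof.* Since $\int a=0$, Proposition 2.1(2) gives

$$
\Big|\int_{\mathbb U}Hq\Big|\lesssim N\int_{\mathbb U}|H'f|
$$

for every holomorphic $H$. Use (4.4) with $h=\zeta^2(1-\bar\zeta_0\zeta)^{-3}$. The left side is $\pi\overline{b_+''(\zeta_0)}$, so $|b_+''(\zeta_0)|\lesssim N\int\varrho^{-3}\lesssim N/y$.

To bound $\hat b(1)$, integrate (4.2) against $d\zeta/(\zeta f)$. The term $w_t$ drops out because $w_t(0)=0$. Write $1/(\zeta f)=1/(\zeta f(0))+H'$. Then $\int|H'f|\lesssim1$, so $|\hat b(1)|\lesssim\|v\|_\infty+N\lesssim N$. The remaining claims follow by integration, since $b(0)=0$. ∎

## 5. Estimates of the conformal map

Fix $\sigma_1\in(0.9,1)$ and let $0.9\le\sigma\le\sigma_1$. At a given time, let $\Lambda_\sigma$ be the least constant such that

$$
|M_h|\le\Lambda_\sigma\int_{\mathbb U}|h|\,\delta^{2\sigma}\qquad\text{for all bounded holomorphic }h.
$$

It is invariant under rotations. With $g_{\zeta_0}=y^{10}\zeta^4(1-\bar\zeta_0\zeta)^{-10}$, we have

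$$
\Lambda_\sigma\approx1+\sup_{\zeta_0\in\mathbb U}y^{-2-2\sigma}|M_{g_{\zeta_0}}|.\tag{5.1}
$$

The lower bound follows by taking $h=1$ and $h=g_{\zeta_0}$. For the upper bound, write $h$ as its cubic Taylor polynomial plus $\zeta^4h_1$, and insert the reproducing formula

$$
\zeta^4h_1(\zeta)=\frac9\pi\int_{\mathbb U} h_1(\zeta_0)\,y^{-2}g_{\zeta_0}(\zeta)\,dA(\zeta_0).
$$

For smooth $f$ the numbers $M_{\zeta^j}$ decay rapidly. Hence $\Lambda_\sigma$ is bounded on compact subintervals of $[t_0,T)$.

**Lemma 5.1.** *Let $\lambda\ge1$ and $\Lambda_\sigma\le\lambda^2$. Then $\|f\|_{C^\sigma(\overline{\mathbb U})}\lesssim\lambda$. Moreover, define*

$$
f_1=|f(1)|,\qquad r=c_0(f_1/\lambda)^{1/\sigma},\qquad\ell=rf_1,\tag{5.2}
$$

*with a sufficiently small constant $c_0$. Then $r\le10^{-3}$ and*

$$
f_1\approx\lambda r^\sigma,\qquad|f(\zeta)|\lesssim\lambda(r+|\zeta-1|)^\sigma,\qquad\ell\lesssim r^\kappa\lesssim\lambda^{-\kappa/2}.\tag{5.3}
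$$

*For $|\zeta-1|\le100r$ we have*

$$
|f-f(1)|\le f_1/100,\qquad|f'|\lesssim f_1/r,\qquad|f''|\lesssim f_1r^{-2}(\delta/r)^{2\sigma-2}.\tag{5.4}
$$

*Proof.* Take $h=\zeta^6(1-\bar\zeta_0\zeta)^{-8}/f$. Then $M_h=\frac\pi{7!}\overline{f^{(6)}(\zeta_0)}$, and (2.1) gives

$$
|f(\zeta_0)|\,|f^{(6)}(\zeta_0)|\lesssim\lambda^2y^{-3}\int_{\mathbb U}\varrho^{-4}\delta^{2\sigma-1}\lesssim\lambda^2y^{2\sigma-6}.\tag{5.5}
$$

Since also $\delta^6|f^{(6)}|\lesssim|f|$, we get $|f^{(6)}|\lesssim\lambda\delta^{\sigma-6}$. Radial integration yields $|f'|\lesssim\lambda\delta^{\sigma-1}$, which is the $C^\sigma$ bound.

For small $c_0$ it follows that $r\le10^{-3}$, and that $|f-f(1)|\le f_1/100$ for $|\zeta-1|\le200r$. Proposition 2.1(1) gives $\lambda r^{1+\sigma}\approx\ell\approx r|f(1-r)|\lesssim r^\kappa$. This proves (5.3).

For $|\zeta-1|\le200r$, estimate (5.5) reads $|f^{(6)}|\lesssim f_1r^{-2\sigma}\delta^{2\sigma-6}$. Where $1-|\zeta|\ge r$ in this region, (2.1) gives $|f^{(j)}|\lesssim f_1r^{-j}$. Integrating radially from $|\zeta|=1-r$ proves (5.4). ∎

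Thus the boundary is flat near $Z(t)$ on the conformal scale $r$, which corresponds to the physical scale $\ell$. We have no lower bound for these scales, and none will be needed.

## 6. Local estimates of the acceleration

Let $L\ge1$, and take $t_0$ so close to $T$ that $L\varepsilon$ is small. Set

$$
\sigma(t)=\sigma_1-L\int_{t_0}^tN\,dt'\ \ge 0.9,\qquad\Lambda(t)=\Lambda_{\sigma(t)}(t),\qquad t_1=\tfrac12(t_0+T).
$$

For $t_*\in(t_1,T)$, put

$$
\lambda^2=\lambda_0^2+\sup_{[t_0,t_*]}\Lambda ,\tag{6.1}
$$

and define $r(t)$ and $\ell(t)$ by (5.2). By (5.3) we can fix $\lambda_0\ge1$, independent of $t_*$, so that $20\ell(t)^2\le t_1-t_0$.

Let $\mathcal N(t)$ be the least number $\ge N(t)$ such that

$$
|q(\zeta)|\le\mathcal N\frac{f_1}r,\qquad|q(\zeta)-q(\zeta')|\le\mathcal N\frac{f_1}r\Big(\frac{|\zeta-\zeta'|}r\Big)^{2\sigma-1}\tag{6.2}
$$

for all $\zeta,\zeta'\in\overline{\mathbb U}$ within distance $4r$ of $1$ with $|\zeta|=|\zeta'|$.

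**Proposition 6.1.** *We have $\int_{t_1}^{t_*}\mathcal N^2dt\le C\varepsilon^2$, with $C$ independent of $L$, $t_0$, $t_*$, $\lambda$ and the particle.*

*Proof.* **Step 1: Freezing the scale.** Apply the maximum principle to $w_t\,r^3(1+r-\zeta)^{-3}$. By (4.2), (4.5) and (5.3),

$$
|w_t|\lesssim N\big(1+\ell\log(1/r)\big)\lesssim N\qquad\text{for }|\zeta-1|\le100r.\tag{6.3}
$$

Fix $t'\in[t_1,t_*]$. For the rest of the proof, $r$ and $\ell$ without argument denote their values at $t'$. Let $J=[t'-20\ell^2,t']$. We claim that

$$
\tfrac12\le r(t)/r\le2,\qquad0.9\le f_1(t)/f_1(t')\le1.1\qquad(t\in J).\tag{6.4}
$$

Go backwards from $t'$ for as long as the first condition holds. Then $|w(1-r,t)-w(1,t)|$ equals $rf_1(t)$ to within one percent. By (6.3) it changes by at most $C\int_JN\lesssim\ell\varepsilon$. This gives the second condition. Furthermore,

$$
|\sigma(t)-\sigma(t')|\log(1/r)\lesssim L\varepsilon\,\ell\log(1/r)\lesssim L\varepsilon .
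$$

So (5.2) gives $0.6\le r(t)/r\le1.6$, and (6.4) follows by continuity.

**Step 2: Rescaling.** Let $B_R^+=\{|\xi|<R,\ \operatorname{Im}\xi>0\}$, $x=\operatorname{Re}\xi$, and $\mathcal C_R=B_R^+\times(-R,0)$. Put

$$
W(\xi,s)=\ell^{-1}w(e^{ir\xi},t'+\ell^2s).
$$

By (5.4) and (6.4), $|W'|\approx1$ and $\|W'\|_{W^2_4(B_{20}^+)}\lesssim1$. Here we use $\sigma>7/8$.

Rescale lengths by $\ell$ and times by $\ell^2$, so that $v$, $P$ and $a$ are multiplied by $\ell$, $\ell^2$ and $\ell^3$. We keep their names and pull them back by $W$. Physical derivatives carry a subscript $z$. Define

$$
m=\ell N,\qquad n=\ell^2N,\qquad\bar n=\|n\|_{L_2(-20,0)},\qquad\Theta=(\nabla_zv,P).
$$

Then $\|m\|_{L_2(-20,0)}\le\varepsilon$, $\ \ell+n\le2m$, and $\ell^2\le\bar n\le\ell$. By Proposition 4.1, (6.3), and (3.5) with $R\approx\ell$, the following hold on $B_{20}^+$:

$$
\|\nabla_zv\|_2\lesssim\ell,\qquad\|a\|_2\lesssim n,\qquad\|\Theta\|_2\lesssim\ell+n,\qquad|v|+|W_s|\lesssim m .
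$$

The material derivative is $\partial_s+Y\cdot\nabla$, where $Y=(v-W_s)/W'$. The field $Y$ is real on the real axis, and

$$
\bar\partial Y=(\overline{W'}/W')\,\bar\partial_zv,\qquad \mathsf c:=(\partial_s+Y\cdot\nabla)\log W'=\partial_zv-\partial Y .
$$

We use local boundary regularity for the stationary Stokes system with zero stress, and for $\bar\partial$ with real boundary values. Both follow from tangential difference quotients, since the coefficients lie in $W_4^2$ and so are multipliers of $H^2$. For $j=1,2$ and $1\le R\le18$ they give

$$
\begin{aligned}
\|\Theta\|_{H^j(B_{R+1}^+)}&\lesssim\ell+n+\|a\|_{H^{j-1}(B_{R+2}^+)},\\
\|Y\|_{H^{j+1}(B_R^+)}+\|\mathsf c\|_{H^j(B_R^+)}&\lesssim m+\|\Theta\|_{H^j(B_{R+1}^+)} .
\end{aligned}\tag{6.5}
$$

**Step 3: The equation for the acceleration.** Differentiate (3.4) in time, with $\Xi$ constant along particles and divergence free at the time considered. By (4.1),

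$$
\int D_ta\cdot\Xi+\mu\int\mathbb D(a):\nabla_z\Xi=\int\mathbb T:(\nabla_z\Xi\,\nabla_zv).\tag{6.6}
$$

Take $\Xi=\nabla_z^\perp\varphi=k\nabla^\perp\varphi$, where $k=1/\overline{W'}$ and $\varphi\in C_0^\infty(\{|\xi|<18\})$ is real. Put $\beta=\overline{W'}a$. The left side of (6.6) becomes

$$
\int(\beta_s+Y\cdot\nabla\beta-\bar{\mathsf c}\beta)\cdot\nabla^\perp\varphi+\operatorname{Re}\int\bar\partial(k\beta)\,\overline{\bar\partial(k\nabla^\perp\varphi)},
$$

with integrals over the upper half-plane.

On the right side, extend the normal by $\boldsymbol n=-iW'/|W'|$, and split off $P_0=P-\mu\,\boldsymbol n\cdot\mathbb D(v)\boldsymbol n$. This function vanishes on the real axis. Its contribution is

$$
-\int P_0\operatorname{tr}(\nabla_z\Xi\,\nabla_zv)=\int\nabla_zP_0\cdot(\Xi\cdot\nabla_z)v .\tag{6.7}
$$

Altogether,

$$
\begin{aligned}
\mathcal L(\beta,\varphi)&:=\int\beta_s\cdot\nabla^\perp\varphi+\operatorname{Re}\int|k|^2\,\bar\partial\beta\,\overline{\bar\partial\nabla^\perp\varphi}\\
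&\phantom{:}=\int(\mathsf E+\mathsf K+\mathsf Z)\cdot\nabla\varphi+\int\mathsf G\cdot(\nabla\varphi,\nabla^2\varphi),
\end{aligned}\tag{6.8}
$$

and $\operatorname{div}\beta=-2|W'|^2\det\nabla_zv$. Here

$$
\mathsf E=Y*\nabla\beta+\mathsf c*\beta,\quad\mathsf K=1*\nabla\beta,\quad\mathsf Z=\nabla P_0*\nabla_zv,\quad\mathsf G=1*\beta+\nabla_zv*\nabla_zv,
$$

and $*$ denotes contractions with coefficients bounded in $W^1_4$.

**Step 4: One derivative.** On $B_{18}^+$, (6.5) with $j=1$ and Ladyzhenskaya's inequality give

$$
\|\mathsf E+\mathsf K\|_{L_2(B_R^+)}\lesssim(1+m)\|\beta\|_{H^1(B_R^+)}\quad(1\le R\le18),\qquad\|(\mathsf G,\operatorname{div}\beta)\|_2\lesssim n+\ell(\ell+n)\lesssim n .
$$

The trace in (6.7) is a sum of two Jacobians. So (2.2), applied after cutting off $P_0$, yields

$$
\Big|\int\mathsf Z\cdot\nabla\varphi\Big|\lesssim\ell(\ell+n)\|\nabla^2\varphi\|_2\lesssim n\|\nabla^2\varphi\|_2 .
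$$

Lemma A.1 applies with $F_1=0$ and $F_2=Cn$. It gives $\|(\beta,\nabla\beta)\|_{L_2(\mathcal C_{17})}\lesssim\bar n$.

**Step 5: A second, tangential derivative.** Let $h=\ell+n+\|\beta\|_{H^1(B_{17}^+)}$, so that $\|h\|_{L_2(-17,0)}\lesssim\ell$. Replace $\varphi$ by $-\partial_x\varphi$ in (6.8), and integrate by parts in every term except the one with $\mathsf K$. This gives an equation for $\mathcal L(\partial_x\beta,\varphi)$. On $B_{15}^+$, (6.5) with $j=2$ and the inequality $\|u^2\|_{H^1}\lesssim\|u\|_2\|u\|_{H^2}$ give

$$
\begin{aligned}
\|\partial_x(\mathsf E+\mathsf Z)\|_{L_2(B_R^+)}&\lesssim m\|\partial_x\beta\|_{H^1(B_R^+)}+F_1, & F_1&=(m+h)\|\beta\|_{H^1(B_{17}^+)}+h^2,\\
\|(\partial_x\mathsf G,\ \mathsf K,\ \partial_x|k|^2\,\nabla\beta,\ \operatorname{div}\partial_x\beta)\|_2&\lesssim F_2, & F_2&=\|\beta\|_{H^1(B_{17}^+)}+\ell h .
\end{aligned}
$$

Since $\ell^2\le\bar n$, we have $\|F_1\|_{L_1}+\|F_2\|_{L_2}\lesssim\bar n$. Lemma A.1 now gives $\|\nabla\partial_x\beta\|_{L_2(\mathcal C_{14})}\lesssim\bar n$.

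**Step 6: Summation.** By the trace theorem, $\|(\beta,\partial_x\beta)\|_{H^1(B_{14}^+)}$ controls $\beta$ in $H^{3/2}\subset C^{2\sigma_1-1}$ on every horizontal segment of $[-9,9]\times[0,9]$. In the original units $q=\ell^{-3}k\beta|f|^2$. Hence

$$
\mathcal N\lesssim N+\ell^{-2}\|(\beta,\partial_x\beta)\|_{H^1(B_{14}^+)},\qquad
\int_{t'-\ell^2}^{t'}\mathcal N^2dt\lesssim\ell^{-2}\bar n^2=\int_JN^2dt .
$$

Cover $[t_1,t_*]$ by consecutive intervals $[t'-\ell(t')^2,t']$, starting from $t_*$. By (6.4), all the corresponding intervals $J$ that contain a given time $t$ have length comparable to $\ell(t)^2$. They therefore have bounded overlap, and summation proves the proposition. ∎

## 7. Classification of the singularities

### 7.1. Growth of the moments

We keep the setting of Section 6. Now $r$, $\ell$, $f_1$ and $\sigma$ are evaluated at the current time.

**Proposition 7.1.** *For $0\le\zeta_0<1$ and $g=g_{\zeta_0}$,*

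$$
\Big|\frac d{dt}M_g\Big|\lesssim\lambda^2y^{2+2\sigma}\big(\mathcal N+N\log(1/y)\big).
$$

*Proof.* We estimate the terms in (4.3). Note that $\varrho\approx y+|\zeta-1|$ and $|g|+y|g_\theta|\lesssim(y/\varrho)^{10}$. Primitives are always estimated along the radius from $0$ to $\zeta$. At a point $\zeta'$ of that radius, $|1-\bar\zeta_0\zeta'|\approx\varrho+1-|\zeta'|$.

**Step 1: The case $y\ge r$.** By (5.3) and (4.5),

$$
|f|\lesssim\lambda\varrho^\sigma,\qquad|\tilde w|\lesssim\lambda\varrho^{1+\sigma},\qquad|G|\lesssim\lambda y^{1+\sigma}(y/\varrho)^8,\qquad|b|\lesssim N\varrho\log(e/y).
$$

The boundary term is therefore $O(\lambda^2y^{2+2\sigma}N\log(e/y))$. Since $\|q/f\|_{L_2(\mathbb U)}\le N$, the area term is $O(\lambda^2y^{2+2\sigma}N)$.

**Step 2: A cancellation estimate.** In this step and the next, $\zeta_0$ is any point of $\mathbb U$ with $|\zeta_0-1|\le2r$. Suppose that $H$ has mean zero on every circle centred at $0$, and that

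$$
\|H\|_{L_2(s/2\le\varrho\le s)}\lesssim y(y/s)^4\qquad\text{for all }s>0.
$$

We claim that

$$
\Big|\int Hq\Big|+\Big|\int H\bar q\Big|\lesssim\mathcal Nf_1\,y\,(y/r)^{2\sigma}.\tag{7.1}
$$

Let $q_0(\zeta)=q(|\zeta|\zeta_0/|\zeta_0|)$ for $|\zeta|>1-r$, and $q_0=0$ otherwise. This function is radial, so it may be subtracted from $q$ in (7.1). For all $s>0$,

$$
\|q\|_{L_2(\varrho\le s)}\lesssim\mathcal Nf_1\,s/r,\qquad\|q-q_0\|_{L_2(\varrho\le s)}\lesssim\mathcal Nf_1(s/r)^{2\sigma}.\tag{7.2}
$$

For $s\le r/2$ this follows from (6.2). For $s\ge r/2$ it follows from $\|q/f\|_2\le N$, (5.3), and $|q_0|\le\mathcal Nf_1/r$. Summing over dyadic $s\gtrsim y$ proves (7.1).

**Step 3: Regularity of $b$.** Use (4.4) with $h=y^9\zeta^8(1-\bar\zeta_0\zeta)^{-9}$. The left side is $\frac{2\pi}{8!}y^9\overline{b_+^{(8)}(\zeta_0)}$. By (2.1), the primitive satisfies

$$
|H|\lesssim f_1^{-1}y\,(y/\varrho)^5\log(4\varrho/\delta).
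$$

It has mean zero on circles because $H(0)=0$. Applying (7.1) to $f_1H/y$ gives

$$
|b_+^{(8)}(\zeta_0)|\lesssim\mathcal N\,y^{-7}(y/r)^{2\sigma}.
$$

On $|\zeta|=1-r$, Lemma 4.3 gives $|b_+^{(j)}|\lesssim Nr^{1-j}$ for $j\ge2$, and $|b_+'|\lesssim N\log(1/r)$. Integrating radially, we obtain

$$
|b_+'''|\lesssim\mathcal Nr^{-2}(\delta/r)^{2\sigma-2}\qquad\text{for }|\arg\zeta|\le r,\ |\zeta|\ge1-r .
$$

Therefore $x\mapsto b(rx)/r$ has norm $O(\mathcal N')$ in $C^{2,2\sigma-1}[-\frac12,\frac12]$, where $\mathcal N'=\mathcal N+N\log(1/r)$.

**Step 4: The boundary term for $y\le r$.** Let $\Phi=b\,\overline{\tilde w}\,w_\theta$ and $x=\theta/r$. On $|x|\le1/2$, the functions $b/(r\mathcal N')$ and $\tilde w/\ell$ are bounded in $C^{2,2\sigma-1}$, and *both vanish at $x=0$*. The function $w_\theta/f_1$ is bounded in $C^{1,2\sigma-1}$. Taylor's formula gives

$$
\Phi=\mathcal N'\ell^2\big(c_2x^2+c_3x^3+O(|x|^{2+2\sigma})\big),\qquad|c_2|+|c_3|\lesssim1 .
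$$

By (4.5) and (5.3), this remains true for all $|\theta|\le\pi$. It also remains true if $x$ is replaced by $r^{-1}\sin\theta$ in the polynomial part. That part is then a trigonometric polynomial of degree three, and it integrates to zero against $g_\theta$, whose frequencies are at least four. Since $\ell^2\approx\lambda^2r^{2+2\sigma}$,

$$
\Big|\int g_\theta\Phi\,d\theta\Big|\lesssim\mathcal N'\lambda^2\int|g_\theta|\,|\theta|^{2+2\sigma}d\theta\lesssim\mathcal N'\lambda^2y^{2+2\sigma}.
$$

This is acceptable, because $\log(1/r)\le\log(1/y)$.

**Step 5: The area term for $y\le r$.** By (5.3) and (5.4),

$$
\overline{\tilde w}=\overline{f(1)}(\bar\zeta-1)+O(f_1\varrho^2/r),\qquad|G|\lesssim f_1y\,(y/\varrho)^8\qquad\text{in }\mathbb U .
$$

By (7.2), the remainder in $\overline{\tilde w}$ contributes $O(\mathcal Nf_1^2y^2(y/r)^2)$. For the other two terms, apply (7.1) to $g(\bar\zeta-1)/y$ and to $G/(f_1y)$. The total is

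$$
O\big(\mathcal Nf_1^2y^2(y/r)^{2\sigma}\big)=O(\mathcal N\lambda^2y^{2+2\sigma}).\qquad∎
$$

### 7.2. Proof of Theorem 1.2

Assertion 1 is Proposition 4.1.

**Assertion 2.** Let $t\in[t_1,t_*]$ and $\zeta_0\in\mathbb U$. By choosing the particle $Z$, we may assume that $\zeta_0\ge0$. The function $y^{2\sigma(t)}$ increases in time, with derivative $2LN\log(1/y)\,y^{2\sigma(t)}$. Integrating Proposition 7.1 and using Proposition 6.1 therefore gives

$$
y^{-2-2\sigma(t)}|M_{g_{\zeta_0}}(t)|\le C\Lambda(t_1)+C\lambda^2\big(\varepsilon+L^{-1}\big).
$$

By (5.1),

$$
\Lambda(t)\le C(1+\Lambda(t_1))+C(\varepsilon+L^{-1})\lambda^2,
$$

with $C$ independent of $L$, $t_0$ and $t_*$. Choose first $L$ large and then $t_0$ close to $T$, so that the last term is at most $\lambda^2/2$. Then (6.1) bounds $\lambda$ independently of $t_*$.

By Lemma 5.1, $f$ is bounded in $C^{\sigma_1-L\varepsilon}(\overline{\mathbb U})$ up to time $T$. This exponent can be taken arbitrarily close to $1$. By (4.2), (4.5) and the maximum principle, $\|w_t\|_\infty\le CN$, so $w$ converges uniformly as $t\to T$. By interpolation it converges in every $C^{1,\sigma}$, $\sigma<1$. Since $|f(0)|\gtrsim1$, the limit is univalent by Hurwitz's theorem.

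**Assertion 3.** In this case $f_1$, and hence $r$, is bounded below uniformly in the particle and in $t$. By (5.4), $w$ is bounded in $C^{2,\gamma}(\overline{\mathbb U})$ for some $\gamma>0$, and it converges to an embedding. Proposition B.1 applies.

**Assertion 4.** Fix $\sigma<1$. By assertion 2, $w_T$ maps $\{|\zeta-\zeta_0|\le s\}$ into $B(z_0,R)$, where $R=C_\sigma s^{1+\sigma}$. Let $R_0>0$ be the distance from $z_0$ to $w_T(\{|\zeta|\le1/2\})$.

Let $\phi$ be $\log|z-z_0|$, truncated below at $\log R$ and above at $\log R_0$. Then $\phi\circ w_T$ equals $\log R$ on $\{|\zeta-\zeta_0|\le s\}$ and $\log R_0$ on $\{|\zeta|\le1/2\}$. The capacity of this condenser in $\mathbb U$ is $(\pi+o(1))/\log(1/s)$. By conformal invariance,

$$
\int_R^{R_0}(2\pi-\vartheta(\rho))\frac{d\rho}\rho=\int_{w_T(\mathbb U)}|\nabla\phi|^2\ge\big(\pi(1+\sigma)+o(1)\big)\log\frac1R .
$$

Letting $R\to0$ and then $\sigma\to1$ gives (1.3). ∎

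### 7.3. Proof of Corollaries 1.3 and 1.4

Corollary 1.3 is immediate from the theorem.

The hypothesis of Corollary 1.4 implies the crosscut condition stated after Definition 1.1, so Theorem 1.2 applies. The chord-arc inequality passes to the $C^1$-limit $w_T$. Since $w_T'$ cannot vanish on an arc, $w_T$ is injective on $\partial\mathbb U$, and $w_T(\partial\mathbb U)$ is a chord-arc curve. In particular it is a quasicircle [Po, Ch. 5].

Hence, for $z_0$ on this curve and $R\le1$, the disc $B(z_0,R)$ contains an exterior disc of radius $cR$. This contradicts (1.3). So $w_T'$ has no zero, and assertion 3 applies. ∎

## Appendix A. A Caccioppoli inequality without pressure

**Lemma A.1.** *Let $1\le R_0\le19$, and let $\beta$ be smooth on the closure of $\mathcal C_{R_0+1}$. Let $\mathcal L$ be as in (6.8), with $|k|\approx1$. Let $F_1,F_2,m\ge0$ be functions of $s$. Suppose that $\|\operatorname{div}\beta\|_{L_2(B_{R_0+1}^+)}\lesssim F_2$, and that*

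$$
|\mathcal L(\beta,\varphi)|\lesssim\big(F_1+(1+m)\|\beta\|_{H^1(B_R^+)}\big)\|\nabla\varphi\|_2+F_2\|\nabla^2\varphi\|_2
$$

*for $R_0\le R\le R_0+1$ and real $\varphi\in C_0^\infty(\{|\xi|<R\})$, with norms taken over the upper half-plane. If $\|m\|_{L_2}$ is sufficiently small, then*

$$
\|\nabla\beta\|_{L_2(\mathcal C_{R_0})}\lesssim\mathcal M:=\|\beta\|_{L_2(\mathcal C_{R_0+1})}+\|F_1\|_{L_1}+\|F_2\|_{L_2}.
$$

*Proof.* Let $R_0\le R<R'\le R_0+1$ and $\rho=R'-R$. Take a cutoff $\chi(\xi,s)$ that equals $1$ on $\mathcal C_R$ and vanishes near $|\xi|\ge R'$ and near $s=-R'$, with derivatives of order $j$ bounded by $C\rho^{-j}$. Put

$$
\mathsf h=\|\beta\|_{H^1(B_{R'}^+)},\qquad\mathsf z=\rho^{-1}\|\beta\|_{L_2(B_{R'}^+)}+F_2 .
$$

For each $s$, define $\Psi\in H^1(\mathbb R^2_+)$ by

$$
\int(\nabla\Psi\cdot\nabla\phi+\rho^{-2}\Psi\phi)=\int\beta\cdot\nabla^\perp(\chi\phi)\qquad\text{for all }\phi\in H^1(\mathbb R^2_+).\tag{A.1}
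$$

This Neumann problem has smooth data, so $\Psi$ is smooth. Its energy $E=\|\nabla\Psi\|_2^2+\rho^{-2}\|\Psi\|_2^2$ satisfies

$$
\|\nabla(\chi\Psi)\|_2\lesssim E^{1/2}\lesssim\rho\,\mathsf z .
$$

The field $e=\chi\beta-\nabla^\perp\Psi$ obeys

$$
\int e\cdot\nabla^\perp\phi=\int(\rho^{-2}\Psi-\beta\cdot\nabla^\perp\chi)\,\phi\qquad\text{for all }\phi.
$$

Thus its tangential trace vanishes and $\|\operatorname{curl}e\|_2\lesssim\mathsf z$. Also $\|\operatorname{div}e\|_2\lesssim\mathsf z$, so $\|\nabla e\|_2\lesssim\mathsf z$. For $\varphi=\chi\Psi$ it follows that

$$
\|\nabla\nabla^\perp\varphi-\chi^2\nabla\beta\|_2\lesssim\mathsf z .
$$

Differentiate (A.1) in $s$ and take $\phi=\Psi$. This gives $\frac12E'=\int\beta_s\cdot\nabla^\perp\varphi+O(\mathsf z^2)$. Korn's inequality in the half-plane gives $\|\chi\nabla\beta\|_2\lesssim\|\chi\bar\partial\beta\|_2+\mathsf z$. The hypothesis on $\mathcal L$ therefore yields

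$$
E'+c\|\chi\nabla\beta\|_2^2\lesssim(F_1+m\mathsf h)E^{1/2}+\mathsf h\mathsf z+\mathsf z^2 .
$$

Integrate from $s=-R'$, where $E=0$, and absorb $\sup_sE$. With $\Phi(R)=\|(\beta,\nabla\beta)\|^2_{L_2(\mathcal C_R)}$ we obtain

$$
\Phi(R)\le\big(\tfrac14+C\|m\|_{L_2}^2\big)\Phi(R')+C(R'-R)^{-2}\mathcal M^2 .
$$

If the first coefficient is at most $1/2$, iteration along $R_j=R_0+1-(3/4)^j$ gives $\Phi(R_0)\lesssim\mathcal M^2$. ∎

## Appendix B. Higher regularity

**Proposition B.1.** *Suppose that the bounds of Proposition 4.1 hold, and that $w(\cdot,t)$ is bounded in $C^{2,\gamma}(\overline{\mathbb U})$, $0<\gamma<1$, and converges to an embedding as $t\to T$. Then the solution is smooth on $[0,T]$.*

*Proof.* The domains are uniformly $C^{2,\gamma}$, so the standard elliptic estimates [ADN, GM] hold uniformly in $t$. Consider the system

$$
\operatorname{Div}(\mathbb T(u,Q)+\mathcal G)=F,\qquad\operatorname{div}u=\mathcal H,\qquad(\mathbb T(u,Q)+\mathcal G)\boldsymbol n=0 .
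$$

For $2\le p<\infty$ we have

$$
\begin{aligned}
\|(\nabla u,Q)\|_p&\lesssim\|(u,F)\|_2+\|(\mathcal G,\mathcal H)\|_p,\\
\|(\nabla u,Q)\|_{W^1_p}&\lesssim\|(u,F)\|_p+\|(\mathcal G,\mathcal H)\|_{W^1_p}.
\end{aligned}\tag{B.1}
$$

**Step 1: Time derivatives.** Let $v_j=D_t^jv$, $P_j=D_t^jP$ and $\Theta_j=(\nabla v_j,P_j)$. Differentiating (3.4) shows that $(v_j,P_j)$ solves the above system with $F=v_{j+1}$. The data $\mathcal G_j$ and $\mathcal H_j$ are sums of products $\Theta_{j_1}\cdots\Theta_{j_l}$ with $l\ge2$ and $\sum(j_i+1)=j+1$. No pressure occurs in $\mathcal H_j$.

We prove by induction that $v_j\in L_\infty(L_2)\cap L_2(H^1)$. This is known for $j=0$. Let $j\ge1$ and assume it for smaller indices. By (B.1), for all finite $p$,

$$
\|\Theta_i\|_p\lesssim1\ \ (i\le j-2),\qquad\|\Theta_{j-1}\|_p\lesssim1+\|v_j\|_2,\qquad\|\Theta_0\|_p\lesssim N .
$$

Set $N_j=N+\|\nabla v_{j-1}\|_2\in L_2(0,T)$. Then

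$$
\|(\mathcal G_j,\mathcal H_j)\|_2\lesssim N_j(1+\|v_j\|_2),\qquad\|\mathcal H_{j+1}\|_1\lesssim\|\nabla v_j\|_2+N_j(1+\|v_j\|_2).
$$

Test the equation with $\nabla\phi$, where $\Delta\phi=P_j$ and $\phi|_{\partial\Omega}=0$. Since $\operatorname{div}v_{j+1}=\mathcal H_{j+1}$, we obtain

$$
\|P_j\|_2\lesssim\|\nabla v_j\|_2+\|\mathcal G_j\|_2+\|\mathcal H_{j+1}\|_1 .
$$

Testing with $v_j$ now gives

$$
\frac d{dt}\|v_j\|_2^2+c\|\nabla v_j\|_2^2\lesssim N_j^2(1+\|v_j\|_2^2),
$$

and Gronwall's inequality closes the induction. By (B.1), every $\Theta_j$ is bounded in $W^1_p$ for all finite $p$. In particular $X$ is bounded in $C^{1,\gamma}$ and is uniformly bi-Lipschitz.

**Step 2: Space derivatives.** On $\Omega_0$, the pairs $(u_j,Q_j)=(v_j,P_j)\circ X$ solve Stokes systems in divergence form whose coefficients are polynomials in $\nabla X$. Suppose that $X$ is bounded in $C^{l,\gamma}$ for some $l\ge1$. Schauder's estimates bound every $(u_j,Q_j)$ in $C^{l,\gamma}\times C^{l-1,\gamma}$.

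Differentiate the system for $u_0$ once, tangentially near the boundary, and recover the normal derivatives from the equations. Since $\nabla^2X$ enters linearly,

$$
\|u_0\|_{C^{l+1,\gamma}}\le C_l(1+\|X\|_{C^{l+1,\gamma}}).
$$

As $\partial_tX=u_0$, Gronwall's inequality bounds $X$ in $C^{l+1,\gamma}$. By induction, all derivatives of $X$, $v\circ X$ and $P\circ X$ are bounded. These functions therefore extend smoothly to $t=T$, and $X(\cdot,T)$ is an embedding. ∎
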